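\documentclass[english]{smfart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\rd}{\mathrm d}\newcommand{\ri}{\mathrm i}
\newcommand{\wh}{\widehat}\newcommand{\ov}{\overline}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rk}{rk}

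\begin{document}
\frontmatter
\title{On the differential Abhyankar problem in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smooth complex affine varieties to which Ramis's solution of the differential Abhyankar conjecture extends. If the \'etale fundamental group is the profinite completion of a free product of cyclic groups, the differential Galois groups of flat bundles are characterized by a condition on monodromy. On every other variety this condition is not sufficient, and no algorithm decides which groups occur.
\end{abstract}

\maketitle
\tableofcontents
\mainmatter

\section{Statement of the results}
Let $U$ be a smooth connected complex affine variety of positive dimension. We denote by $\Pi$ its topological fundamental group and by $\wh\Pi$ the profinite completion of $\Pi$. A \emph{flat bundle} on $U$ is an algebraic vector bundle with an integrable connection, \emph{possibly irregular at infinity}. We say that a linear algebraic group $G$ \emph{occurs on $U$} if it is isomorphic to the differential Galois group of a flat bundle on $U$. Let $L(G)$ be the closed normal subgroup generated by the tori of $G$.

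If one is free to shrink $U$, every group occurs, as follows from \cite{TT79}. For a fixed curve $U$, Ramis proved that $G$ occurs if and only if there is a homomorphism $\Pi\to G/L(G)$ with Zariski dense image (\cite{Ram96}; see also \cite{Put98} and \cite[Chap.\,11]{PS03}). This is the differential counterpart of Abhyankar's conjecture on coverings of affine curves in characteristic $p$. Abhyankar also stated his conjecture in higher dimension, notably for complements of normal crossing divisors in $\PP^n$ (see \cite{HOPS18}), where Harbater and van der Put \cite{HP02} disproved it by finding a further obstruction. The corresponding correction to Ramis's criterion consists in asking that the homomorphism lift to $G$:
\begin{enumerate}
\item[(R)]
there is a homomorphism $\rho:\Pi\to G$ such that $\rho(\Pi)L(G)$ is Zariski dense in~$G$.
\end{enumerate}
This condition is always necessary. On a curve it is that of Ramis, since $\Pi$ is free.

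We settle the question of its sufficiency for every $U$. To our knowledge, it had only been studied for curves. The answer depends on a property of $U$ for which we have three descriptions, compared in Section \ref{subsec:proofprop}.

\begin{proposition}\label{prop:curvelike}
The following properties are equivalent.
\begin{enumerate}
\item[(a)]
The group $\wh\Pi$ is isomorphic to the profinite completion of a free product of finitely many (finite or infinite) cyclic groups.
\item[(b)]
There is a morphism from $U$ onto a smooth affine curve whose general fibre is connected and has a fundamental group with trivial image in $\wh\Pi$.
\item[(c)]
For every finite quotient $F$ of $\Pi$, some connected \'etale Galois covering of $U$ with group $F$ has a nonconstant equivariant morphism to a smooth affine curve on which $F$ acts faithfully.
\end{enumerate}
\end{proposition}

We then say that $U$ is \emph{curve-like}. In the algorithmic statements below, $U$ is fixed, and the input is a subgroup of a general linear group given by polynomial equations with rational coefficients.

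\begin{theorem}\label{th:main}\mbox{}
\begin{enumerate}
\item\label{th:main1}
If $U$ is curve-like, a linear algebraic group occurs on $U$ if and only if it satisfies \textup{(R)}, and this can be decided by an algorithm.
\item\label{th:main2}
If $U$ is not curve-like, no algorithm decides whether a linear algebraic group occurs on $U$. This is already so for the groups $(N\rtimes\TT)\rtimes F$ satisfying \textup{(R)}, where $N$ is unipotent of class two, $\TT$ is a torus, and $F$ is a finite group which only depends on~$U$.
\end{enumerate}
\end{theorem}

Thus (R) is sufficient exactly on curve-like varieties, and on the other ones no effective condition can replace it. In Abhyankar's setting we obtain the following.

\begin{corollary}
Let $U$ be the complement in $\PP^n$, $n\geq2$, of a normal crossing divisor whose irreducible components have degrees $d_1,\dots,d_s$, with $s\geq1$.
\begin{enumerate}
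\item
If $s=1$, $G$ occurs if and only if $G/L(G)$ is generated by the class of an element $g\in G$ with $g^{d_1}=1$.
\item
If $s=2$ and $\gcd(d_1,d_2)=1$, $G$ occurs if and only if $G/L(G)$ has a Zariski dense cyclic subgroup.
\item
In all other cases, for instance on $(\CC^*)^n$, the problem is undecidable.
\end{enumerate}
\end{corollary}

Indeed, $\Pi$ is abelian by the theorem of Fulton and Deligne \cite{Del81} and the Lefschetz theorem. So $\Pi=\ZZ^s/\ZZ(d_1,\dots,d_s)$, and (a) holds if and only if this group is cyclic.

The main external input for Theorem \ref{th:main}\eqref{th:main2} is the factorization theorem of Loray, Pereira and Touzet \cite{LPT16}. Combining it with a computation of Stokes multipliers (Proposition \ref{prop:CdF}), we show that commutators in a Galois group force exponential factors to be functionally dependent. We then encode Diophantine equations in such dependence relations. The general idea of recovering field operations from algebraic dependence is known from \cite{EH91}.

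\section{Flat bundles and fibrations over curves}
\subsection{Notation}
All fields are finitely generated extensions of $\CC$. A flat bundle over such a field $K$ is a finite dimensional $K$-vector space with an integrable connection. We denote de~Rham cohomology by $H^i(K,\cM)$, or by $H^i(V,\cM)$ for a flat bundle on a smooth connected variety $V$. The space $H^1$ classifies the extensions of the trivial bundle by $\cM$. If $k\subset K$ and $\cM$ is a flat bundle over $k$, we say that $\cM_K=K\otimes_k\cM$ \emph{comes from $k$}.

A \emph{pencil} of $K$ is a subfield $k$ of transcendence degree one which is algebraically closed in $K$. Two distinct pencils intersect in $\CC$. If $k,k'$ are pencils and $\omega\in\Omega^1_k$, $\omega'\in\Omega^1_{k'}$ are nonzero, then $\omega\wedge\omega'=0$ if and only if $k=k'$.

\subsection{Galois groups}
The representations of $\Gal(\cM)$ correspond to the subquotients of the tensor constructions on $\cM$. We use the following standard facts (see \cite{Kat87,PS03}, and \cite{Del70} for the last one).
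\begin{enumerate}
\item[(G1)]
The Galois group of a flat bundle on $V$ is that of its restriction to $\CC(V)$.
\item[(G2)]
If $k\subset K$, then $\Gal(\cM_K)$ has finite index in $\Gal(\cM)$. If $k$ is algebraically closed in $K$, both groups are equal, so that flat subbundles and horizontal sections of $\cM_K$ come from $k$. (A flat subbundle of a pullback is constant along connected fibres.)
\item[(G3)]
Regularity can be tested on curves. For a regular flat bundle, the monodromy is Zariski dense in the Galois group, and the de~Rham cohomology is that of the associated local system.
\end{enumerate}
An extension of representations which splits on a subgroup of finite index is split. Hence the restriction and pullback maps in (G1) and (G2) are injective on $H^1$.

\subsection{Fibrations}\label{subsec:fib}
By a \emph{fibration} we mean a morphism $f:U\to C$ onto a smooth affine curve, with connected general fibre. By Stein factorization, any nonconstant morphism to an affine curve factors through a fibration.

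Let $C^\circ\subset C$ be a dense open set over which $f$ is topologically locally trivial, and let $\Phi_f\subset\Pi$ be the image of the fundamental group of a fibre over $C^\circ$. This is a normal subgroup. The group $\Gamma_f=\Pi/\Phi_f$ is the quotient of $\pi_1(C^\circ)$ by the relations $\gamma_o^{m_o}=1$, where $\gamma_o$ is a loop around $o\in C\smallsetminus C^\circ$ and $m_o$ is the gcd of the multiplicities in the fibre over $o$. So $\Gamma_f$ is the fundamental group of the orbicurve $(C,(m_o))$. Since $C$ is affine, it is a free product of finitely many cyclic groups.

If the orbicurve is not hyperbolic, $\Gamma_f$ is cyclic or is $\ZZ/2*\ZZ/2$. On the other hand, a smooth quasi-projective variety has, up to isomorphism, only finitely many surjective morphisms to hyperbolic orbicurves (\cite[Prop.\,2.8]{CS08}; see also \cite{Dz08}). Therefore, \emph{apart from finite cyclic groups, the groups $\Gamma_f$ fall into finitely many isomorphism classes}.

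\subsection{Proof of Proposition \ref{prop:curvelike}}\label{subsec:proofprop}
Assume (b). A surjection $\Pi\to F$ factors through $\Gamma_f$, and so defines a ramified $F$-covering of $C$, to which the covering of $U$ maps equivariantly. This gives (c).

Assume (c). For a finitely generated group $\Gamma$, let $\Gamma(n)$ be the intersection of its subgroups of index $\leq n$. Apply (c) to the finite group $F=\Pi/\Pi(n)$. Since $F(n)$ is trivial, any surjection $\Pi\to F$ has kernel $\Pi(n)$. If $V\to C'$ is the morphism given by (c), the covering $V$ is trivial over the general fibre of $U\to C'/F$. We thus get a fibration $f_n$ with $\Phi_{f_n}\subset\Pi(n)$, that is,
\[
\Pi/\Pi(n)\simeq\Gamma_{f_n}/\Gamma_{f_n}(n).
\]
If infinitely many $\Gamma_{f_n}$ are cyclic, so are all finite quotients of $\Pi$. Then $H_1(U,\ZZ)$ is cyclic and $\wh\Pi$ is its completion. Otherwise, there is a fibration $f$ with $\Gamma_f\simeq\Gamma_{f_n}$ for infinitely many $n$. For these $n$, the surjection $\Pi/\Pi(n)\to\Gamma_f/\Gamma_f(n)$ is bijective, so $\wh\Pi\simeq\wh\Gamma_f$. This gives (a).

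Assume now that $\wh\Pi=\wh\Gamma$ with $\Gamma$ as in (a). If $\Gamma$ is finite, it is cyclic, of order $d$ say. On the corresponding covering $V$, which is affine, choose a nonconstant function $g$ on which $\Gamma$ acts by a faithful character. The covering $V$ is trivial over the nonzero fibres of $g^d:U\to\CC$, whence (b).

If $\Gamma$ is infinite, choose a normal subgroup $\Gamma'$ of finite index, free of rank $s\geq1$, such that $F=\Gamma/\Gamma'$ acts faithfully on $H^1(\Gamma',\QQ)$. This is clearly possible for $\ZZ$ and $\ZZ/2*\ZZ/2$. In the other cases any torsion free normal subgroup of finite index will do, because a nontrivial automorphism of a curve of negative Euler characteristic acts nontrivially on its $H^1$. Let $V\to U$ be the corresponding covering, so that $\pi_1(V)$ has profinite completion $\wh{\Gamma'}$.

We claim that $V$ has a fibration $f':V\to C'$ with $b_1(C')=s$. If $s=1$, a smooth compactification of $V$ has $b_1=0$ by parity. So $V$ carries a nonconstant unit, and we take its Stein factorization. If $s\geq2$, we have $\dim H^1(V,\chi)=s-1$ for every character $\chi\neq1$ of finite order, since this number only depends on the profinite completion. By semicontinuity, $H^1(V,\chi)\neq0$ for every $\chi$ in the character torus $(\CC^*)^s$. Arapura's theorem \cite[Prop.\,V.1.7]{Ara97} then gives a morphism with connected general fibre onto a smooth curve $C'$, such that all characters come from $C'$ and $H^1(V,\chi)=H^1(C',\chi)$ with finitely many exceptions. So $b_1(C')=s$ and $C'$ has Euler characteristic $1-s$. It is therefore affine, and the claim is proved.

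The surjection $\wh{\pi_1(V)}\to\wh{\pi_1(C')}$ between free profinite groups of rank $s$ is bijective, so $\Phi_{f'}$ has trivial image in $\wh{\pi_1(V)}$. No other fibration of $V$ has this property, since its general fibre would dominate $C'$ and would give an infinite subgroup of $\pi_1(C')$. Hence $F$ acts on $C'$. The action is faithful, since it is so on $H^1(C',\QQ)=H^1(V,\QQ)$. The general fibres of $U\to C'/F$ are then isomorphic images of those of $f'$, and (b) follows.\qed

\section{Irregular flat bundles of rank one}\label{sec:rankone}
In this section we show that two flat bundles of rank one come from the same curve as soon as sufficiently many cup products vanish. We fix a smooth connected affine variety $V$ with function field $K$, and an integer $r$ such that $\pi_1(V)$ is generated by $r$ elements. For any local system of rank one on $V$, the dimension of $H^1$ is then at most~$r$. In particular, the genus $g$ of a pencil of $K$ satisfies $2g\leq r$.

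We first replace flat bundles with differential forms.

\begin{lemma}\label{lem:theta}
There is a homomorphism $\theta$ from the group of isomorphism classes of flat bundles of rank one over $K$ to the group of closed forms in $\Omega^1_K$, with the following properties: its kernel is the torsion subgroup, it commutes with the $\CC$-automorphisms of $K$, and $\theta(\cL)\in\Omega^1_k$ if $\cL$ comes from a pencil $k$.
\end{lemma}

\begin{proof}
For a smooth model $V'$ of $K$, Hodge theory \cite{Del71} gives a functorial decomposition $H^1(V',\CC)=F^1\oplus H^{0,1}$. Here $F^1$ is identified with the space of logarithmic one-forms on a good compactification, and $H^{0,1}$ is conjugate to the subspace of holomorphic ones. Let $\lambda(c)$ be the logarithmic form attached in this way to a class $c$. The map $\lambda$ is injective on real classes.

Fix a $\QQ$-linear map $\varepsilon:\CC\to\RR$ with kernel $2\pi\ri\QQ$. If $\cL=(K,\rd+\omega)$, choose $V'$ on which $\omega$ is regular, regard $[\omega]$ as a homomorphism $H_1(V',\ZZ)\to\CC$, and set
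\[
\theta(\cL)=\omega-\lambda([\omega])+\lambda(\varepsilon\circ[\omega]).
\]
This expression is additive and vanishes for $\omega=\rd\log h$, so $\theta$ is well defined. It is functorial for $\CC$-embeddings of fields. If $\theta(\cL)=0$, applying $\lambda$ to its class gives $\varepsilon\circ[\omega]=0$, and then $\omega=\lambda([\omega])$. So $\cL$ is regular with finite monodromy, hence torsion.
\end{proof}

\begin{lemma}\label{lem:LPT}
Let $\cL$ be a flat bundle of rank one on $V$ with $\dim H^1(V,\cL)>r$. Over $K$, it comes from a flat bundle $\cL_0$ over a unique pencil $k=k(\cL)$, and
\[
H^1(V,\cL)\subset H^1(k,\cL_0)\subset H^1(K,\cL).
\]
Let $\ov C$ be the smooth projective curve with function field $k$ and let $S$ be the set of irregular singular points of $\cL_0$. Then $1\leq\#S\leq r+1$, and $k\subset K$ defines a morphism $V\to\ov C\smallsetminus S$.
\end{lemma}

\begin{proof}
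By (G3), $\cL$ is irregular, hence not torsion. A nonzero class in $H^1(V,\cL)$ defines a non-split extension $\cE$ of $(K,\rd)$ by $\cL$, whose Galois group is therefore $\CC\rtimes\CC^*$.

We use the following consequence of \cite[Th.\,E]{LPT16}. If a flat meromorphic $\mathfrak{sl}_2$-connection on a projective manifold is irregular, then either the identity component of its projective Galois group is abelian, or it is projectively birationally equivalent to the pullback of a connection on a curve. We apply this to $\cE\otimes\cL^{-1/2}$, where $\cL^{-1/2}=(K,\rd-\omega/2)$ if $\cL=(K,\rd+\omega)$. We find that $\End\cE$ comes from a pencil~$k$. By (G2), so do its subbundles $\cL\subset\cE=\Hom(\cE/\cL,\cE)$, and so does the extension class. The pencil $k$ does not depend on the class, since $0\neq\theta(\cL)\in\Omega^1_k$.

The set $S$ is nonempty because $\cL$ is irregular. No divisor of $V$ is sent to a point of~$S$, since $\cL$ would be irregular along it. The regular functions on the affine curve $\ov C\smallsetminus S$ thus pull back to regular functions on $V$. Finally, $\#S-1\leq b_1(\ov C\smallsetminus S)\leq b_1(V)\leq r$.
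\end{proof}

The next statement is an irregular analogue of the Castelnuovo--de~Franchis theorem.

\begin{proposition}\label{prop:CdF}
Let $\cL,\cL'$ be flat bundles of rank one on $V$, and let $W\subset H^1(V,\cL)$ and $W'\subset H^1(V,\cL')$ be subspaces of dimension $3r+3$. If the product $W\otimes W'\to H^2(K,\cL\otimes\cL')$ is zero, then $k(\cL)=k(\cL')$.
\end{proposition}

\begin{proof}
We use the notation of Lemma \ref{lem:LPT}, with a prime for $\cL'$, and we represent the classes in $W$ by a vector space of forms $\alpha\in\Omega^1_k$. At each $o\in S$ we have the Stokes multipliers $c_s(\alpha)$ of Section \ref{subsec:mult}, indexed by exponents $s$ which are distinct modulo $\ZZ$.

Let us show that, at some $o\in S$, at least two of the linear forms $c_s$ are nonzero on~$W$. Assume the contrary. By Lemma \ref{lem:mult}, at most $\#S$ linear conditions ensure that $\alpha$ has a meromorphic primitive $g_o$, for the connection of $\cL_0$, near each $o\in S$. This primitive is unique, by irregularity. At most $r$ further conditions ensure that the class vanishes in the cohomology of the local system of $\cL$. Choose a small dense open set $C^\circ\subset\ov C\smallsetminus S$ and a small dense open set $V^\circ\subset V$ above it. Since $k$ is algebraically closed in $K$, the map $\pi_1(V^\circ)\to\pi_1(C^\circ)$ is onto, and pullback is injective on the $H^1$ of local systems. So $\alpha$ has a holomorphic primitive $g$ on $C^\circ$, which we choose linear in $\alpha$. Each $g-g_o$ is horizontal, so at most $\#S$ further conditions give $g=g_o$ for all $o\in S$. At the remaining punctures $\cL_0$ is regular and $g$ is automatically meromorphic. Then $g\in k$ and the class of $\alpha$ is zero. Hence $\dim W\leq2\#S+r\leq3r+2$, a contradiction.

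The same holds for $W'$. We can therefore choose $o\in S$, $o'\in S'$, exponents $s,s'$ at these points, and forms $\alpha,\beta$ with classes in $W,W'$, such that
\begin{equation}\label{eq:nonzero}
s+s'\notin\ZZ,\qquad c_s(\alpha)\neq0,\qquad c_{s'}(\beta)\neq0.
\end{equation}

Assume that $k\neq k'$. Then $K_0=kk'$ is the function field of $\ov C\times\ov{C'}$, and $K$ is finite over a purely transcendental extension of $K_0$. The twisted form $\alpha\wedge\beta$ is exact over~$K$. By taking a trace and then specializing the transcendental variables, we see that it is exact over $K_0$. We pass to the germ at $(o,o')$, with the variables $u=z^{-d}$ and $v=z'^{-d'}$ of Section \ref{subsec:mult}, and we take an isotypic component for the action of the roots of unity on $z$ and $z'$. This gives
\begin{equation}\label{eq:exact}
e^{u+v}u^{s-1}v^{s'-1}a_s(u)b_{s'}(v)\,\rd u\wedge\rd v=\rd\bigl(e^{u+v}u^sv^{s'}\eta\bigr),
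\end{equation}
where $a_s,b_{s'}$ are the components of $\alpha,\beta$ as in \eqref{eq:components}, and $\eta$ is a germ of meromorphic one-form in $(1/u,1/v)$.

Set $u=tw$ and $v=t(1-w)$, so that $\rd u\wedge\rd v=-t\,\rd t\wedge\rd w$. A denominator of $\eta$ takes the form $t^{-e}(h(w)+O(1/t))$, uniformly on compact subsets of $\CC\smallsetminus\{0,1\}$, where $h$ is a nonzero rational function. Choose a Pochhammer double loop $\Delta$ around $0$ and $1$ which avoids the zeros of $h$. Then choose a Hankel contour $\cH$ in the $t$-plane, of radius so large that $\cH\times\Delta$ avoids the poles of $\eta$. On this cycle $\eta$ has polynomial growth, $e^t$ decays exponentially, and $w^s(1-w)^{s'}$ is single valued. By Stokes' formula, the integral of \eqref{eq:exact} over $\cH\times\Delta$ is zero.

On the other hand, the formulas of Hankel and Pochhammer \cite[\S\S12.22, 12.43]{WW} give, for all $p,p'\in\CC$ and a suitable choice of orientation and branches,
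\begin{align*}
\int_\cH e^tt^{p+p'-1}\rd t\int_\Delta w^{p-1}(1-w)^{p'-1}\rd w
&=\frac{2\pi\ri\,(1-e^{2\pi\ri p})(1-e^{2\pi\ri p'})\,\Gamma(p)\Gamma(p')}{\Gamma(1-p-p')\,\Gamma(p+p')}\\
&=(e^{2\pi\ri(p+p')}-1)\,\frac{2\pi\ri}{\Gamma(1-p)}\,\frac{2\pi\ri}{\Gamma(1-p')}.
\end{align*}
The Laurent series of $a_s$ and $b_{s'}$ can be integrated term by term. By \eqref{eq:cs}, the integral of the left-hand side of \eqref{eq:exact} is thus
\[
\pm(e^{2\pi\ri(s+s')}-1)\,c_s(\alpha)\,c_{s'}(\beta).
\]
This is nonzero by \eqref{eq:nonzero}, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{th:main}}
Let us first check that (R) is necessary on any $U$. If $G$ occurs, a faithful representation of $G/L(G)$ defines a flat bundle whose Galois group contains no nontrivial torus. Its restrictions to curves have trivial exponential tori, so they are regular. By (G3), the monodromy $\rho:\Pi\to G$ has a dense image in $G/L(G)$.

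\subsubsection*{The case where $U$ is curve-like}
Let $f:U\to C$ be as in Proposition \ref{prop:curvelike}(b), let $C^\circ$ be as in Section \ref{subsec:fib}, and let $\rho$ be as in (R). A finitely generated linear group is residually finite, so $\rho$ is trivial on $\Phi_f$. It thus defines $\rho_0:\pi_1(C^\circ)\to G$ with the same image. Fix an embedding $G\subset\GL(W)$ and a point $\infty\notin C$ of the smooth compactification $\ov C$. Let $\gamma$ be the image by $\rho_0$ of a loop around $\infty$.

We extend the local system $\rho_0$ to a meromorphic connection $\cM_0$ on $\ov C$. At $\infty$ we use the germ with monodromy $\gamma$ given by Proposition \ref{prop:local}, and at the other punctures we use the regular singular extension. By GAGA, $\cM_0$ is algebraic. An element of its Picard--Vessiot field which is fixed by the monodromy and by the local Galois group at $\infty$ is meromorphic on $\ov C$. These two groups therefore generate a dense subgroup of $\Gal(\cM_0)$. They lie in $G$, and the second one contains $L(G)$, so $\Gal(\cM_0)=G$.

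By (G2), the flat bundle $f^*\cM_0$ on $f^{-1}(C^\circ)$ also has Galois group $G$. It is regular, with trivial local monodromy, along each component of $U\smallsetminus f^{-1}(C^\circ)$. So it extends as a flat bundle in codimension one. The reflexive extension to $U$ is coherent and has a connection, hence is a flat bundle. Thus $G$ occurs on $U$.

It remains to decide (R). One computes $G/G^\circ$, the finitely many surjections $\Pi\to G/G^\circ$, and for each of them generators $\gamma_i$ of its kernel. The group $G^\circ/L(G)$ is unipotent, and $\Lie L(G)$ is spanned by the semisimple elements of $\Lie G$. So a lifting $\rho$ of such a surjection satisfies (R) if and only if these elements and the logarithms of the unipotent parts of the $\rho(\gamma_i)$ generate $\Lie G$. The existence of such a $\rho$ is a first order statement about the field $\CC$ with algebraic parameters, and it is decided by elimination of quantifiers.\qed

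\subsubsection*{The case where $U$ is not curve-like}
We fix a finite quotient $F$ of $\Pi$ for which Proposition \ref{prop:curvelike}(c) fails; it is nontrivial. We choose $r$ such that every subgroup of index $\#F$ in $\Pi$ is generated by $r$ elements, and we set
\[
m=3r+3,\qquad\nu=r+3.
\]

By a \emph{system} $\Sigma$ in unknowns $c_1,\dots,c_n$ we mean the equation $c_1=1$ together with finitely many equations $c_i+c_j=c_l$ and $c_ic_j=c_l$, including $c_1c_j=c_j$ for all $j$. Given a polynomial equation over $\ZZ$, write each unknown as a difference of two new ones, arrange that both sides are nonzero with positive coefficients, and name all intermediate results. This produces a system which has a solution in positive integers if the equation is solvable in $\ZZ$, and no solution in $\ZZ$ otherwise. By Matiyasevich's theorem \cite{Mat70}, no algorithm distinguishes these two cases.

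We attach to $\Sigma$ a finite list of groups. Consider the variables
\[
T_{a,\tau},\quad X_{i,\tau},\quad Y_{i,\tau}\qquad(1\leq a\leq\nu,\ 1\leq i\leq n,\ \tau\in F),
\]
on which $F$ acts by left translation of $\tau$. We omit the index $\tau$ when $\tau=1$. Let $M$ be the group of polynomials of degree $\leq2$ in these variables, with coefficients in $\ZZ$, modulo constants. Let $\cP$ be the finite set consisting of the following pairs $(q,q')\in M^2$:
\begin{enumerate}
\item[(P1)]
$(\ell,\ell^2)$, where $\ell$ is a linear form whose coefficient on $T_1$ is in $\{4,5,6,7\}$ and whose other coefficients are in $\{0,1,2,3\}$;
\item[(P2)]
$(T_1,X_i)$ and $(Y_1,Y_i)$, for $1\leq i\leq n$;
\item[(P3)]
$(X_iY_{1,\sigma},X_lY_{j,\sigma})$, for $\sigma\in F$ and each equation $c_ic_j=c_l$ of $\Sigma$.
\end{enumerate}
An $F$-stable subgroup $\Lambda\subset M$ is \emph{admissible} if the following holds:
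\begin{enumerate}
\item[(A1)]
in the monomial basis, $\Lambda$ is the kernel of an integral matrix with $4\rk M$ rows and entries in $[-4,4]$;
\item[(A2)]
$\Lambda$ contains $X_iX_j-X_l$ for each equation $c_i+c_j=c_l$ of $\Sigma$, and every element of $M$ in the variables $T_1,\dots,T_\nu,X_1$ which becomes constant when $T_a=t^a$ and $X_1=t^\nu+1$;
\item[(A3)]
$\Lambda$ contains no variable and, for $\sigma\neq1$, neither $T_1-T_{1,\sigma}$ nor its square.
\end{enumerate}
The admissible subgroups form a finite list, computable from $\Sigma$.

For such a $\Lambda$, let $\TT$ be the torus with character group $\Xi=(M/\Lambda)\oplus\ZZ^{F\times\cP}$, and let $(e_{\tau,p})$ be the basis of the second summand. For $\tau\in F$ and $p=(q,q')\in\cP$, set
\[
\chi^0_{\tau,p}=e_{\tau,p},\qquad\chi^1_{\tau,p}=2e_{\tau,p}+\tau q,\qquad\chi^2_{\tau,p}=3e_{\tau,p}+\tau q'.
\]
All these characters are distinct. Let $A^i_{\tau,p}$ be the space $\CC^m$ on which $\TT$ acts by $\chi^i_{\tau,p}$. Consider the Lie algebra
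\[
\mathfrak n=\bigoplus_{\tau,p}\Bigl(A^0_{\tau,p}\oplus A^1_{\tau,p}\oplus A^2_{\tau,p}\oplus(A^0_{\tau,p}\otimes A^1_{\tau,p})\oplus(A^0_{\tau,p}\otimes A^2_{\tau,p})\Bigr),
\]
where $[a,b]=a\otimes b$ for $a\in A^0_{\tau,p}$ and $b\in A^1_{\tau,p}\oplus A^2_{\tau,p}$, the other brackets between summands being zero. Let $N$ be the associated unipotent group. The group $F$ acts on $\Xi$ and permutes the summands of $\mathfrak n$ compatibly, and we set
\[
G_\Lambda=(N\rtimes\TT)\rtimes F.
\]
The torus $\TT$ has no zero weight on $\mathfrak n$. Hence $L(G_\Lambda)=N\rtimes\TT$, and $G_\Lambda$ satisfies (R) through $\Pi\to F\subset G_\Lambda$. For the same reason, the sum of the adjoint representation and of a faithful monomial representation of $\TT\rtimes F$ is faithful. Equations over $\QQ$ for its image are computable by elimination.

Theorem \ref{th:main}\eqref{th:main2} now follows from the next two lemmas: an algorithm deciding which $G_\Lambda$ occur would decide the solvability of Diophantine equations.

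\begin{lemma}\label{lem:sound}
If $G_\Lambda$ occurs on $U$ for some admissible $\Lambda$, then $\Sigma$ has a solution in~$\ZZ$.
\end{lemma}

\begin{proof}
The quotient $F$ of $G_\Lambda$ defines a connected \'etale $F$-covering $V\to U$, with function field $K$, over which the Galois group is $N\rtimes\TT$. Each $\chi\in\Xi$ defines a flat bundle $\cL_\chi$ of rank one on $V$. Over $K$, the homomorphism $\chi\mapsto\cL_\chi$ is injective and $F$-equivariant. Since $\Xi$ is torsion free, so is $\chi\mapsto\theta(\chi):=\theta(\cL_\chi)$.

\emph{Step 1: pencils.}
Fix $p=(q,q')\in\cP$ and omit the indices $(1,p)$. A nonzero linear form on $A^i$ defines a non-split extension of the trivial representation of $N\rtimes\TT$ by~$\chi^i$. We thus get subspaces $W^i\subset H^1(V,\cL_{\chi^i})$ of dimension $m$. Let $a^*,b^*$ be linear forms on $A^0,A^i$, with $i=1$ or $2$. They define an upper triangular representation of dimension three, in which $\TT$ acts by $(\chi^0+\chi^i,\chi^i,0)$ and $\mathfrak n$ acts with entries $a^*$, $b^*$, $a^*\otimes b^*$ in positions $(1,2)$, $(2,3)$, $(1,3)$. Write the corresponding connection in an adapted basis over $K$. The $(1,3)$ entry of its integrability condition says that the product of the classes attached to $a^*$ and $b^*$ is zero. By Proposition \ref{prop:CdF}, the three bundles $\cL_{\chi^i}$ come from a single pencil $k_p$. Therefore
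\begin{equation}\label{eq:dep}
\theta(q),\theta(q')\in\Omega^1_{k_p},\quad\text{and so}\quad\theta(q)\wedge\theta(q')=0.
\end{equation}

Let $k$ be the pencil attached to $(T_1,X_1)$. It is not stable under $F$. Otherwise $F$ would act faithfully on it, since the forms $\sigma\theta(T_1)$ are distinct by (A3). By Lemma \ref{lem:LPT}, $V$ would then map equivariantly onto an affine curve with function field $k$, contrary to the choice of $F$. In particular, the nonzero forms $\theta(T_{1,\sigma})\in\Omega^1_{\sigma k}$ are not all proportional over $K$.

\emph{Step 2: multiplication.}
Regard $\theta(\ell)$ and $\theta(\ell^2)$ as polynomials, of degrees one and two, in the coefficients of a linear form $\ell$, with values in $\Omega^1_K$. By (P1) and \eqref{eq:dep}, the cubic polynomial $\theta(\ell)\wedge\theta(\ell^2)$ vanishes on a product of sets with four elements, hence identically. By Step 1, the coordinates of $\theta(\ell)$ in a $K$-basis of $\Omega^1_K$ have no common factor. It follows that
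\begin{equation}\label{eq:square}
\theta(\ell^2)=2z(\ell)\,\theta(\ell)
\end{equation}
for a linear function $z$ with values in $K$. It is unique, hence $F$-equivariant. As the values of $\theta$ are closed, we have $\rd z(\ell)\wedge\theta(\ell)=0$, and the same argument gives $\rd z(\ell)=\kappa\,\theta(\ell)$ for some $\kappa\in K$. Then $\rd\kappa\wedge\theta(\ell)=0$ for all $\ell$, so $\kappa\in\CC$.

If $\kappa$ were zero, the values of $z$ would be constants, and equivariance would give $z(T_1-T_{1,\sigma})=0$. By \eqref{eq:square}, this contradicts (A3). So $\kappa\neq0$. For $q\in M$, let $q(z)\in K/\CC$ be obtained by replacing each variable with its image by $z$. By polarizing \eqref{eq:square} we find
\[
\kappa\,\theta(q)=\rd\bigl(q(z)\bigr).
\]
Consequently, $q(z)$ is constant if and only if $q\in\Lambda$, and $\rd q(z)\wedge\rd q'(z)=0$ for $(q,q')\in\cP$.

\emph{Step 3: integers.}
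Set $t_a=z(T_a)$, $t=t_1$ and $x_i=z(X_i)$. By (P2) and (A3), $t$ and the $x_i$ are nonconstant elements of $k$. We now use (A2). The elements $t_2-t^2$, $t_3-tt_2$ and $t_2^2-tt_3$ are constant, which forces $t_2=t^2$. Since $t_{a+1}-tt_a$ and $tt_{a+1}-t_2t_a$ are constant, we get $t_a=t^a$ by induction. Since $x_1-t_\nu$ and $t(x_1-t_\nu-1)$ are constant, we get $x_1=t^\nu+1$.

The $z(Y_j)$ are nonconstant elements of a single pencil $k'$. As $k$ is not $F$-stable, there is a $\sigma$ with $\sigma k'\neq k$. Set $y_j=z(Y_{j,\sigma})$, and define $c_i\in k$ and $c'_j\in\sigma k'$ by
\[
\rd\log x_i=c_i\,\rd\log x_1,\qquad\rd\log y_j=c'_j\,\rd\log y_1.
\]
We have $c_1=c'_1=1$. For each multiplicative equation of $\Sigma$, (P3) gives $c_ic'_j=c_l$. Taking $i=1$ and $l=j$, we find $c_j=c'_j\in k\cap\sigma k'=\CC$. So the $c_i$ are complex numbers satisfying the multiplicative equations. For an additive equation, $x_ix_j-x_l$ is constant, so $(c_i+c_j)x_ix_j=c_lx_l$. As $x_l$ is nonconstant, $c_i+c_j=c_l$.

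Taking residues at a zero of $x_1$ shows that $c_i\in\QQ$. If $c_i$ had a denominator $b>1$, then $x_1$ would be a $b$-th power in $k$. So $k$ would contain the function field of the curve $w^b=t^\nu+1$, and by the Riemann--Hurwitz formula its genus would satisfy $2g\geq(b-1)(\nu-2)>r$. This is impossible, hence $c_i\in\ZZ$.
\end{proof}

\begin{lemma}\label{lem:complete}
If $\Sigma$ has a solution $(c_i)$ in positive integers, then $G_\Lambda$ occurs on $U$ for some admissible $\Lambda$.
\end{lemma}

\begin{proof}
Let $R$ be the polynomial ring $\ZZ[t_\tau,y_\tau\mid\tau\in F]$, and set $x_\tau=t_\tau^\nu+1$. Let $\Lambda$ be the kernel of the substitution
\[
\ev:M\to R/\ZZ,\qquad T_{a,\tau}\mapsto t_\tau^a,\quad X_{i,\tau}\mapsto x_\tau^{c_i},\quad Y_{i,\tau}\mapsto y_\tau^{c_i}.
\]
It is $F$-stable and satisfies (A2) and (A3). The monomials in the $t_\tau,x_\tau,y_\tau$ of degree $<\nu$ in each $t_\tau$ form a $\ZZ$-basis of $R$. In this basis, the absolute values of the coefficients of the image of a monomial of degree $\leq2$ add up to at most $4$, the largest case being that of $(x_\tau-1)(x_\sigma-1)$. This gives (A1), so $\Lambda$ is admissible.

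For $p=(q,q')\in\cP$, both $\ev q$ and $\ev q'$ are polynomials in one nonconstant element $g_p\in R$. We take the image of $\ell$ for (P1), $t_1$ or $y_1$ for (P2), and $x_1^{c_i}y_\sigma$ for (P3). The translates $\tau g_p$, $\tau\in F$, are distinct; for (P1) this is seen on the terms which are linear in the $t_\tau$. Choose $D$ larger than $m$, than $\#F$, and than the degrees of all $\ev q,\ev q'$ as polynomials in $g_p$. Choose complex numbers $\lambda_{p,d}$ which, together with $1$, are linearly independent over $\QQ$. We extend $\ev$ to an equivariant homomorphism
\[
\varphi:\Xi\to(R\otimes\CC)/\CC,\qquad\varphi(e_{\tau,p})=\sum_{d=1}^D\lambda_{p,d}(\tau g_p)^d.
\]
Then $\varphi(\chi^i_{\tau,p})$ is a polynomial of degree $D$ in $\tau g_p$. Moreover, $\varphi$ is injective. Indeed, if it kills $q+\sum n_{\tau,p}e_{\tau,p}$, then $\ev q$ and all the sums $\sum_\tau n_{\tau,p}(\tau g_p)^d$ are constant. By differentiating and using a Vandermonde determinant, we get $n_{\tau,p}=0$.

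Let $V\to U$ be a connected \'etale $F$-covering. Two functions $t,y\in\cO(V)$ define an equivariant ring homomorphism $R\otimes\CC\to\cO(V)$, with $t_\tau\mapsto\tau t$ and $y_\tau\mapsto\tau y$. Since $V$ is affine and $F$ acts freely, we can prescribe $t$ and $y$ on any finite number of orbits. We can therefore make this homomorphism injective up to any given degree. So we may regard $\varphi$ as an equivariant injection $\Xi\to\cO(V)/\CC$, and each $g_p$ as a nonconstant function on $V$.

We view $\rd\varphi$ as a one-form with values in $\Lie\TT$. With $(\xi^{i,j}_{\tau,p})_{0\leq j<m}$ the standard basis of $A^i_{\tau,p}$, set
\[
\omega=\rd\varphi+\sum_{\tau,p,i,j}\xi^{i,j}_{\tau,p}\,(\tau g_p)^j\,\rd(\tau g_p)\in\Lie G_\Lambda\otimes\Omega^1(V).
\]
This form is closed and $F$-invariant. It satisfies $[\omega,\omega]=0$, because any nonzero bracket involves two forms which are multiples of the same $\rd(\tau g_p)$. For each representation $W$ of $G_\Lambda$, the flat bundle $(\cO_V\otimes W,\rd+\omega)$ descends to $U$, and this defines an exact tensor functor. For $W$ faithful, the Galois group on $U$ is thus a subgroup of $G_\Lambda$. It maps onto $F$, since $V$ is connected. It remains to show that the Galois group $H\subset N\rtimes\TT$ on $V$ is the whole of $N\rtimes\TT$.

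For $\chi\neq0$, the function $\varphi(\chi)$ is nonconstant, so $\rd+\rd\varphi(\chi)$ is nontrivial. Hence $H$ maps onto $\TT$, and the image of $H\cap N$ in $N/[N,N]=\bigoplus A^i_{\tau,p}$ is a $\TT$-stable subspace. Suppose that it is proper. Since the weights are distinct, it is killed by a nonzero linear form $a^*$ on a single $A^i_{\tau,p}$. On the two-dimensional representation defined by~$a^*$, the group $H$ then acts through $\TT$, so the corresponding extension of flat bundles splits.

But this extension is the pullback by $\tau g_p$ of an extension on the affine line. The class of the latter is that of $Q(w)\rd w$ for the connection $\rd+\rd P$, where $\deg P=D$, $Q\neq0$ and $\deg Q<m\leq D-1$. This class is nonzero, since $\deg(h'+P'h)\geq D-1$ for every nonzero polynomial $h$. It remains nonzero on $V$ by (G1) and (G2), a contradiction. So $H\cap N$ maps onto $N/[N,N]$. As $N$ is nilpotent, $H$ contains $N$.
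\end{proof}

\appendix
\refstepcounter{section}
\section*{Appendix. Stokes data in dimension one}
We collect here the two local results used above. The first one is classical. The second one refines Ramis's local construction (see \cite[Chap.\,11]{PS03}) by prescribing the topological monodromy.

\subsection{Stokes multipliers of a one-form}\label{subsec:mult}
Consider a germ of irregular meromorphic connection of rank one. In a suitable coordinate $z$ and a suitable basis, it reads $\nabla=\rd+\rd u+\mu\,\rd z/z$, with $u=z^{-d}$, $d\geq1$ and $\mu\in\CC$. Thus $e^uz^\mu\nabla g=\rd(e^uz^\mu g)$. A germ of meromorphic one-form $\alpha$ decomposes under $z\mapsto e^{2\pi\ri/d}z$ as
\begin{equation}\label{eq:components}
z^\mu\alpha=\sum_su^{s-1}a_s(u)\,\rd u,
\end{equation}
where $s$ runs over the numbers $-(\mu+j)/d$, $0\leq j<d$, and $a_s=\sum_na_{s,n}u^n$ is meromorphic at $u=\infty$. Let $\cH$ be a Hankel contour: it comes from $-\infty$ with argument $-\pi$, follows a large circle, and returns to $-\infty$ with argument $\pi$. We set
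\begin{equation}\label{eq:cs}
c_s(\alpha)=\int_\cH e^uu^{s-1}a_s(u)\,\rd u=\sum_na_{s,n}\frac{2\pi\ri}{\Gamma(1-s-n)}.
\end{equation}

\begin{lemma}\label{lem:mult}
We have $\alpha=\nabla g$ for some meromorphic germ $g$ if and only if all the $c_s(\alpha)$ vanish.
\end{lemma}

\begin{proof}
We can treat each component of \eqref{eq:components} separately, and the condition is clearly necessary. Conversely, let $I(u)$ be the primitive of $e^uu^{s-1}a_s(u)$ which tends to zero in the direction $\arg u=-\pi$. If $c_s(\alpha)=0$, it also tends to zero in the direction $\arg u=\pi$, so $I(e^{2\pi\ri}u)=e^{2\pi\ri s}I(u)$. Then $e^{-u}u^{-s}I(u)$ is single valued. It has polynomial growth, as one sees by integrating from $-\infty$ along horizontal half-lines, with a bounded detour around the disc. So it is meromorphic.
\end{proof}

\subsection{Prescribing the monodromy}
We use the classification by Stokes matrices and Ramis's density theorem \cite[Th.\,8.10, Prop.\,8.12, Th.\,9.11]{PS03}. Suppose given on a vector space $W$:
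\begin{itemize}
\item
a grading $W=\bigoplus W_q$ indexed by polar parts $q\in\bigoplus_{a\in\QQ_{>0}}\CC z^{-a}$;
\item
an automorphism $\gamma_0$ which permutes the $W_q$ as the monodromy permutes the~$q$;
\item
for each direction in $[0,2\pi)$, a Stokes matrix in $\mathrm{Id}+\bigoplus\Hom(W_q,W_{q'})$, the sum being over the pairs such that $e^{q'-q}$ has maximal decay in this direction.
\end{itemize}
These data come from a germ of meromorphic connection with solution space $W$. Its topological monodromy is the product of $\gamma_0$ and of the Stokes matrices, ordered by their directions. Its Galois group is generated, as an algebraic group, by $\gamma_0$, the Stokes matrices and the exponential torus. The latter acts on each $W_q$ by $q$, and its character group is the $\ZZ$-span of the $q$ with $W_q\neq0$.

\begin{proposition}\label{prop:local}
Let $G\subset\GL(W)$ be a linear algebraic group and let $\gamma\in G$. There is a germ of meromorphic connection with solution space $W$ and monodromy $\gamma$, whose Galois group contains $L(G)$ and is contained in $G$.
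\end{proposition}

\begin{proof}
Let $\TT$ be a maximal torus of $G$. The weight vectors $\xi\in\Lie G$ of nonzero weight are nilpotent. The groups $\exp(\CC\xi)$ generate, as an abstract group, a closed connected subgroup $L'$. The group $G^\circ$ is generated by $L'$ and the centralizer of $\TT$ in $G^\circ$, so $L'\TT$ is normal in $G^\circ$. It therefore contains all maximal tori, hence $L(G)$. In particular, $\gamma^{-1}\TT\gamma=h^{-1}\TT h$ for some $h\in L'$, and $\gamma_0=\gamma h^{-1}$ normalizes $\TT$. We can thus write
\[
\gamma=\gamma_0\exp(\xi_1)\cdots\exp(\xi_s),
\]
where $\xi_i$ has weight $\chi_i\neq0$. By inserting factors $\exp(\xi)\exp(-\xi)$, we can assume that the $\xi_i$ span all the weight spaces of nonzero weight.

The element $\gamma_0$ acts with finite order on the character group $X^*(\TT)$. Send an eigenbasis of $X^*(\TT)\otimes\CC$ to distinct monomials $z^{-a}$, with $a>s$ rational, on which the monodromy acts with the same eigenvalues. We obtain an equivariant injective homomorphism $\chi\mapsto q(\chi)$. It turns the weight decomposition of $W$ into a grading compatible with $\gamma_0$, with exponential torus $\TT$.

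The directions of maximal decay of $e^{q(\chi_i)}$ form an arithmetic progression of step less than $2\pi/s$. We can therefore choose one of them in $(0,2\pi)$ for each $i$, in such a way that they are distinct and come in any prescribed order. We take $\exp(\xi_i)$ as the Stokes matrix in the direction attached to $i$, and the identity in all other directions. This is allowed, because $\exp(\xi_i)-\mathrm{Id}$ shifts weights by positive multiples of $\chi_i$. With the appropriate order, the monodromy is $\gamma$. The Galois group is generated by $\TT$, $\gamma_0$ and the $\exp(\xi_i)$, so it lies between $L'\TT$ and $G$.
\end{proof}

\backmatter
\begin{thebibliography}{HOPS18}

\bibitem[Ara97]{Ara97}
D.~Arapura, Geometry of cohomology support loci for local systems I, \emph{J.~Algebraic Geom.} \textbf{6} (1997), 563--597.

\bibitem[CS08]{CS08}
K.~Corlette and C.~Simpson, On the classification of rank-two representations of quasiprojective fundamental groups, \emph{Compos. Math.} \textbf{144} (2008), 1271--1331.

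\bibitem[Del70]{Del70}
P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lect. Notes in Math., vol.~163, Springer, 1970.

\bibitem[Del71]{Del71}
P.~Deligne, Th\'eorie de Hodge II, \emph{Publ. Math. IH\'ES} \textbf{40} (1971), 5--57.

\bibitem[Del81]{Del81}
P.~Deligne, Le groupe fondamental du compl\'ement d'une courbe plane n'ayant que des points doubles ordinaires est ab\'elien (d'apr\`es W.~Fulton), S\'eminaire Bourbaki, exp.~543, Lect. Notes in Math., vol.~842, Springer, 1981.

\bibitem[Dz08]{Dz08}
T.~Delzant, Trees, valuations and the Green--Lazarsfeld set, \emph{Geom. Funct. Anal.} \textbf{18} (2008), 1236--1250.

\bibitem[EH91]{EH91}
D.~Evans and E.~Hrushovski, Projective planes in algebraically closed fields, \emph{Proc. London Math. Soc.} \textbf{62} (1991), 1--24.

\bibitem[HOPS18]{HOPS18}
D.~Harbater, A.~Obus, R.~Pries and K.~Stevenson, Abhyankar's conjectures in Galois theory: current status and future directions, \emph{Bull. Amer. Math. Soc.} \textbf{55} (2018), 239--287.

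\bibitem[HP02]{HP02}
D.~Harbater and M.~van der Put, Valued fields and covers in characteristic $p$ (with an appendix by R.~Guralnick), in \emph{Valuation theory and its applications I}, Fields Inst. Commun., vol.~32, Amer. Math. Soc., 2002.

\bibitem[Kat87]{Kat87}
N.~Katz, On the calculation of some differential Galois groups, \emph{Invent. Math.} \textbf{87} (1987), 13--61.

\bibitem[LPT16]{LPT16}
F.~Loray, J.\,V.~Pereira and F.~Touzet, Representations of quasi-projective groups, flat connections and transversely projective foliations, \emph{J.~\'Ec. polytech. Math.} \textbf{3} (2016), 263--308.

\bibitem[Mat70]{Mat70}
Yu.~Matiyasevich, Enumerable sets are Diophantine, \emph{Dokl. Akad. Nauk SSSR} \textbf{191} (1970), 279--282.

\bibitem[Put98]{Put98}
M.~van der Put, Recent work on differential Galois theory, S\'eminaire Bourbaki, exp.~849, \emph{Ast\'erisque} \textbf{252} (1998), 341--367.

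\bibitem[PS03]{PS03}
M.~van der Put and M.\,F.~Singer, \emph{Galois theory of linear differential equations}, Grundlehren Math. Wiss., vol.~328, Springer, 2003.

\bibitem[Ram96]{Ram96}
J.-P.~Ramis, About the inverse problem in differential Galois theory: the differential Abhyankar conjecture, in \emph{The Stokes phenomenon and Hilbert's 16th problem (Groningen, 1995)}, World Scientific, 1996.

\bibitem[TT79]{TT79}
C.~Tretkoff and M.~Tretkoff, Solution of the inverse problem of differential Galois theory in the classical case, \emph{Amer. J. Math.} \textbf{101} (1979), 1327--1332.

\bibitem[WW27]{WW}
E.\,T.~Whittaker and G.\,N.~Watson, \emph{A course of modern analysis}, 4th ed., Cambridge University Press, 1927.

\end{thebibliography}
\end{document}
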